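\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=1.12in]{geometry}
\usepackage{amsmath,amssymb,mathtools,enumitem,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\B}{\mathbf B}
\newcommand{\bku}{\mathbf{ku}}
\newcommand{\fm}{\mathfrak m}
\newcommand{\cO}{\mathcal O}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\Orb}{\mathrm{Orb}}
\newcommand{\Tori}{\mathrm{Tori}}
\newcommand{\Lat}{\mathrm{Lat}}
\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\TMF}{\mathrm{TMF}}
\newcommand{\sslash}{/\!\!/}
\newcommand{\iHom}{\underline{\operatorname{Hom}}}
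\DeclareMathOperator{\Ell}{Ell}
\DeclareMathOperator{\QCoh}{QCoh}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\map}{map}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator*{\colim}{colim}

\title[The equivariant $\sigma$-orientation]{The $\sigma$-Orientation of Equivariant Elliptic Cohomology for Compact Lie Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 55N34; Secondary 55N91, 55P91, 55P43, 58J26}
\keywords{equivariant elliptic cohomology, topological modular forms, sigma orientation, Witten genus, theorem of the cube}

\begin{document}

\begin{abstract}
We construct the $\sigma$-orientation of equivariant elliptic cohomology for all compact Lie groups and all oriented spectral elliptic curves, including the universal curve that defines equivariant $\TMF$. The orientation is $E_\infty$ and natural in the group, and the space of such orientations is contractible. Thus every complex equivariant vector bundle whose first two Borel Chern classes are trivialized has a canonical Thom class. The proof uses descent to the scheme of divisors to isolate an obstruction, which is then shown to vanish on each chromatic stratum. As applications, we obtain a Witten genus with values in $\TMF^G$, periodicity with respect to every representation of a finite group, and twists by decomposable classes of degree four.
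\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A basic question about a multiplicative cohomology theory is which vector bundles have Thom classes in it. In a complex oriented theory every complex bundle does, and Landweber's theorem produces such theories from formal group laws. Li \cite{Li} recently proved a Landweber exact functor theorem for abelian compact Lie groups $G$, and applied it to the equivariant elliptic cohomology of Lurie \cite{Lur09} and Gepner--Meier \cite{GM}. The complex orientations involved exist only locally on $\Hom(G^*,E)$. As observed at the end of \cite{Li}, already the circle-equivariant theory has no global complex orientation: the Thom sheaf of the standard character is the nontrivial line bundle $\cO_E(-[0])$. This raises the question of which equivariant bundles have global Thom classes, and whether these classes can be chosen coherently.

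For the trivial group the answer is the $\sigma$-orientation. Ando, Hopkins and Strickland \cite{AHS} deduced from the theorem of the cube that every elliptic spectrum receives a canonical ring map from $MU\langle6\rangle$, the bordism spectrum of complex bundles with $c_1$ and $c_2$ trivialized. Ando, Hopkins and Rezk \cite{AHR} refined this to an $E_\infty$-map $M\mathrm{String}\to\mathrm{tmf}$.

An equivariant version has long been expected, since it would explain the rigidity of the Witten genus. Ando \cite{And} constructed Thom classes in complex analytic circle-equivariant elliptic cohomology and proposed a functorial description of them. Ando and Greenlees \cite{AG} constructed the orientation for complex bundles in the rational circle-equivariant theory. Berwick-Evans and Tripathy \cite{BET} studied a complex analytic version for general compact Lie groups. Integrally, Lurie \cite[\S5]{Lur09} outlined how the orientation should arise from a ``$2$-equivariant'' structure. Lin and Yamashita \cite{LY} obtained Thom isomorphisms in equivariant $\TMF$ for string representations of a class of groups built from unitary, special unitary and symplectic groups, and conjectured that they exist for all compact Lie groups. To our knowledge, no integral construction for general groups has appeared. In this paper we give one for complex bundles, and we prove that it is unique.

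Following \cite{AHR}, we regard an orientation as a null-homotopy of a $J$-homomorphism, and we analyze it by chromatic fracture. Our source and target, however, are functors of the group. Two facts then make the problem rigid. The first is that the elliptic cohomology of $\B U(n)$ is controlled by the scheme of degree $n$ divisors on $E$, which is a projective bundle over $E$. This picture goes back to Ginzburg, Kapranov and Vasserot \cite{GKV}, and the idea of using these projective spaces to produce Thom isomorphisms is taken from \cite{LY}. It removes all obstructions except one, which is built from powers of the augmentation ideal $I$ of the representation ring. The second fact is that the derived functor of $I^3$ vanishes on the fundamental groupoid of a torus of dimension at most two. This is a homotopy coherent form of the theorem of the cube, and it removes the remaining obstruction.

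\subsection{Statement of main results}
Let $E$ be an oriented spectral elliptic curve over an $E_\infty$-ring $R$, or over a non-connective spectral Deligne--Mumford stack. We write $R_G^*$ for the associated $G$-equivariant cohomology theory. The universal curve gives $\TMF_G^*$.

Let $\Orb$ be the global orbit category of abelian compact Lie groups. For such a group $A$, let $\bku(A)$ be the connective $K$-theory spectrum of its complex representations, and let $P(A)$ be the Picard spectrum of the spectral scheme $\Hom(A^*,E)$. Sending a representation to its Thom sheaf defines a map of presheaves of spectra on $\Orb$,
\[
J\colon\bku\longrightarrow P .
\]
Let $\mathbf{bu}\langle6\rangle\to\bku$ classify virtual representations of rank zero whose Borel classes $c_1$ and $c_2$ are trivialized. Precise definitions are given in Section~\ref{sec:background}.

\begin{theorem}[Theorem~\ref{thm:main}]\label{intro:main}
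The space of null-homotopies of the composite
\[
\mathbf{bu}\langle6\rangle\longrightarrow\bku\xrightarrow{\ J\ }P
\]
is contractible.
\end{theorem}

We call the resulting null-homotopy the \emph{equivariant $\sigma$-orientation}. For the trivial group it is an $E_\infty$-map $MU\langle6\rangle\to R$ refining the orientation of \cite{AHS}; see Proposition~\ref{prop:AHS}. Our construction does not use the nonequivariant orientation as an input.

Equivariant elliptic cohomology is determined by abelian orbits, so the theorem applies to all compact Lie groups. A \emph{$U\langle6\rangle$-structure} on a virtual complex $G$-vector bundle over $X$ is a lift to $BU\langle6\rangle$ of the classifying map $X_{hG}\to BU$ of its reduced Borel construction. Such a structure exists exactly when $c_1$ and $c_2$ vanish in $H^*(X_{hG};\ZZ)$.

\begin{corollary}[Corollary~\ref{cor:Thom}]\label{intro:Thom}
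Let $G$ be a compact Lie group, and let $V$ and $V'$ be complex $G$-vector bundles of ranks $n$ and $n'$ over a $G$-CW complex $X$. A $U\langle6\rangle$-structure on $V-V'$ determines an $R_G^*(X)$-linear isomorphism
\[
\widetilde R_G^{\,*+2n}(X^V)\cong\widetilde R_G^{\,*+2n'}(X^{V'}).
\]
These isomorphisms are natural in $X$, $G$ and $R$, and they are compatible with direct sums.
\end{corollary}

In particular, closed $G$-manifolds with a normal $U\langle6\rangle$-structure have a genus with values in $\TMF_G^*(\mathrm{pt})$. If $G$ is finite, then $\TMF_G$ is periodic with respect to $2|G|(V-\dim V)$ for every complex representation $V$. See Corollary~\ref{cor:genus}. We also obtain part of Lurie's $2$-equivariant structure: invertible twists attached to decomposable classes in $H^4(X_{hG};\ZZ)$, and units attached to all classes in $H^3(X_{hG};\ZZ)$. See Corollary~\ref{cor:levels}.

All bundles in this paper are complex. We do not treat real string bundles, so the conjecture of \cite{LY} is addressed only for complex representations.

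\subsection{Outline}
In Section~\ref{sec:background} we recall equivariant elliptic cohomology and introduce a filtration $\fm^k$ of $\bku$ with $\fm^3=\mathbf{bu}\langle6\rangle$. In Section~\ref{sec:divisors} we use descent to divisors to show that $J$ vanishes on $\fm\otimes_{\bku}\fm^2$. In Section~\ref{sec:gluing} we show that the fibre of $\fm\otimes_{\bku}\fm^2\to\fm^3$ carries no obstructions, first on each chromatic stratum and then by gluing. In Section~\ref{sec:orientation} we prove Theorem~\ref{intro:main} and its consequences.

\section{Background of equivariant elliptic cohomology}\label{sec:background}

\subsection{Presheaves on the orbit category}
The $\infty$-category $\Orb$ has an object $\B A$ for each abelian compact Lie group $A$, and $\Map(\B A,\B C)=\Hom(A,C)\times BC$. We identify $\B A$ with the presheaf it represents, and write $Y(A)$ for the value of a presheaf $Y$ at $\B A$. The trivial group is denoted by $e$.

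Tensor products and truncations of presheaves of spectra are formed levelwise. We write $\Map$ for mapping spaces and $\map$ for mapping spectra. The internal Hom is given by $\iHom(Y,Z)(A)=\map(Y\otimes\B A_+,Z)$.

Evaluation at $e$ has a right adjoint, which sends $Z$ to the presheaf $A\mapsto Z^{BA}$. For a compact Lie group $G$ and a $G$-CW complex $X$, let $X\sslash G$ be the presheaf whose value at $A$ is the homotopy quotient by $G$ of the space of pairs $(\varphi\colon A\to G,\ x\in X^{\varphi(A)})$. Its value at $e$ is $X_{hG}$. We put $\B G=\mathrm{pt}\sslash G$.

Let $\Tori\subset\Orb$ be the full subcategory of tori, and let $q\colon\Tori\to\Lat$ be the functor to its homotopy category. A presheaf on $\Lat$ is a covariant functor of the character lattice, which we denote by $M=T^*$. The presheaf $\Hom(-,T)$ is the quotient of $\B T$ by the translation action of the space $BT$. Hence the right adjoint of $q^*$ is given by
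\begin{equation}\label{eq:q}
(q_*Z)(T)=Z(T)^{hBT},\qquad\text{and}\qquad (q_*q^*Z)(T)=Z(T)^{B^2T}.
\end{equation}

For $A$ abelian, choose an exact sequence $1\to A\to T\to T'\to1$ with $T$ and $T'$ tori. Let $T^\bullet=T\times(T')^{\bullet}$ be the cobar construction, so that $(T^\bullet)^*$ is a simplicial resolution of $A^*$. For every torus $S$ we have $\Map(\B A,\B S)\simeq|\Map(\B T^\bullet,\B S)|$. Therefore the left Kan extension to $\Orb$ of a presheaf $Y$ on $\Tori$ has value $|Y(T^\bullet)|$ at $A$.

\begin{definition}
A presheaf of spectra $Y$ on $\Orb$ is \emph{toral} if $|Y(T^\bullet)|\to Y(A)$ is an equivalence for all $A$.
\end{definition}

Maps out of a toral presheaf can be computed on $\Tori$. Toral presheaves are closed under fibres, cofibres and relative tensor products, since these operations commute with geometric realization.

\subsection{Thom sheaves}
By \cite{Lur18}, oriented elliptic curves are classified by a non-connective spectral Deligne--Mumford stack with underlying stack $\mathcal M_{ell}$ and global sections $\TMF$. Its affine \'etale charts are even, weakly periodic, Landweber exact rings of height at most two. Until Section~\ref{sec:orientation}, we fix such a chart $R_0$ and an $E_\infty$-algebra $R$ over $R_0$. We let $E$ be the induced curve over $R$, and $E_0$ its underlying curve over $\pi_0R$. An invertible sheaf is \emph{flat} if $\pi_0$ is a line bundle and $\pi_*=\pi_0\otimes_{\pi_0R}\pi_*R$.

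Gepner and Meier \cite{GM} construct a product-preserving functor $\B A\mapsto\Ell(A)=\Hom(A^*,E)$ from $\Orb$ to flat spectral schemes over $R$. The underlying scheme of $\Ell(A)$ is $\Ell_0(A)=\Hom(A^*,E_0)$. For a presheaf of spaces $X$, put
\[
\QCoh(X)=\lim_{\B A\to X}\QCoh(\Ell(A)),
\]
and write $\Gamma(X,-)$ for global sections. Equivariant elliptic cohomology is defined by
\[
R_G^*(X)=\pi_{-*}\Gamma(X\sslash G,\cO).
\]
We shall use three presheaves of spectra:
\[
\cO(A)=\Gamma(\Ell(A),\cO),\qquad P(A)=\mathrm{pic}\,\QCoh(\Ell(A)),\qquad U(A)=\mathrm{gl}_1\,\cO(A).
\]
Thus $U=\tau_{\geq0}\Sigma^{-1}P$. For a torus $T$, the $R$-module $\cO(T)$ is perfect, and $\pi_*\cO(T)$ has a natural finite filtration with quotients
\begin{equation}\label{eq:coh}
\Lambda^jM\otimes_{\ZZ}\bigl(H^1(E_0,\cO)^{\otimes j}\otimes_{\pi_0R}\pi_{*+j}R\bigr),\qquad j\geq0 .
\end{equation}

For a finite $A$-complex $X$, let $\cE_A(X)\in\QCoh(\Ell(A))$ be the pushforward of $\cO$ along $X\sslash A\to\B A$. Write $\widetilde\cE_A$ for the reduced version. We use the following results, in which $T$ is a torus and $X,Y$ are finite $T$-complexes.
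\begin{enumerate}[label=\textup{(E\arabic*)},leftmargin=3em]
\item For every homomorphism $\rho\colon A\to T$, the map $\rho^*\cE_T(X)\to\cE_A(X)$ is an equivalence \cite[Theorem 14.19(2)]{GLP}.
\item The map $\cE_T(X)\otimes\cE_T(Y)\to\cE_T(X\times Y)$ is an equivalence \cite[Theorem 14.19(3)]{GLP}.
\item For the standard character $L$ of $S^1$, the map $S^0\to S^L$ identifies $\widetilde\cE_{S^1}(S^L)$ with $\cO_E(-[0])$ \cite[Lemma 9.1]{GM}.
\end{enumerate}

Let $\cV=\coprod_n\B U(n)$, the presheaf of complex representations under direct sum, and put $\cL(V)=\widetilde\cE_A(S^V)$. As pushforward is right adjoint to pullback, $\cL$ is lax symmetric monoidal and lax natural in $\B A$. Every representation of $A$ is pulled back from a torus. So (E1) and (E2) show that all the comparison maps are equivalences, and (E3) shows that $\cL(V)$ is a flat invertible sheaf. We obtain a map of presheaves of $E_\infty$-monoids $\cV\to\Omega^\infty P$. Its group completion is
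\[
J\colon\bku\longrightarrow P .
\]
It commutes with base change in $R$.

\subsection{A filtration of equivariant $K$-theory}
The tensor product makes $\bku$ a presheaf of $E_\infty$-rings, with $\pi_*\bku(A)=RU(A)[\beta]$ and $RU(A)=\ZZ[A^*]$. Let $I\subset RU$ be the augmentation ideal, and put $I^k=RU$ for $k\leq0$. There is a natural ring map $\bku(A)\to ku^{BA}$.

\begin{definition}
For $k\geq0$, put
\[
\fm^k(A)=\tau_{\geq0}\Bigl(\bku(A)\times_{ku^{BA}}(\tau_{\geq2k}ku)^{BA}\Bigr).
\]
We write $\fm=\fm^1$ and $\mathbf{bu}\langle6\rangle=\fm^3$.
\end{definition}

The Whitehead filtration of $ku$ is multiplicative, so the $\fm^k$ form a multiplicative filtration of $\bku$. For tori it is a form of the Rees filtration in Greenlees's connective $K$-theory \cite{Gre}.

\begin{lemma}\label{lem:filtration}
\begin{enumerate}[label=\textup{(\roman*)}]
\item On tori, $\fm^k$ is even and $\pi_{2j}\fm^k=I^{k-j}\beta^j$ for $j\geq0$.
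\item The presheaves $\bku$, $\fm$, $\fm^2$ and $\fm^3$ are toral.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $C_k(A)=(\tau_{<2k}ku)^{BA}$ and $Y_k=\fib(\bku\to C_k)$, so that $\fm^k=\tau_{\geq0}Y_k$. If $\chi_1,\dots,\chi_r$ is a basis of $T^*$, then $\pi_*C_k(T)=\ZZ[\beta][[y_1,\dots,y_r]]/\beta^k$, where $|y_i|=-2$ and $\chi_i-1\mapsto\beta y_i$. In degree $2j\geq0$ this is $\beta^jRU/I^{k-j}$, which proves (i).

Since $\ZZ[T^*]$ is free over $\ZZ[(T')^*]$, the presheaf $\bku$ is toral. The Eilenberg--Moore theorem for $BA\to BT\to BT'$ shows that $A\mapsto H\ZZ^{BA}$ is toral. Hence $C_k$ and $Y_k$ are toral. It remains to show that $|\tau_{<0}Y_k(T^\bullet)|$ lies in negative degrees for $k\leq3$.

On tori, $\tau_{<0}Y_k=\Sigma^{-1}\tau_{<0}C_k$. For $m\geq1$, the presheaf $\pi_{-2m}C_k$ is filtered by the functors $\Sym^dM$ with $m\leq d\leq m+k-1$. The realization $|\Sym^d(T^\bullet)^*|$ is computed by the Koszul complex with terms $\Lambda^j(T')^*\otimes\Sym^{d-j}T^*$. Its top differential is injective, so its homology lies in degrees at most $d-1$. Thus $|\tau_{<0}Y_k(T^\bullet)|$ lies in degrees at most $-1-2m+(m+k-2)\leq k-4<0$.
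\end{proof}

\section{Descent to the scheme of divisors}\label{sec:divisors}

In this section we compare $\B U(n)$ with $\B S^1$ along the determinant. Fix $n\geq1$ and an abelian compact Lie group $A$. Let $T\subset U(n)$ be the diagonal torus, and put $\Fl=U(n)/T$.

Let $D_n$ be the scheme of relative effective divisors of degree $n$ on $E_0$. The map $E_0^n\to D_n$ is finite locally free of degree $n!$. The sum map $D_n\to E_0$ is a projective bundle of relative dimension $n-1$. Put
\[
B=\B U(n)\times\B A,\qquad H=D_n\times\Ell_0(A).
\]
Let $X_\bullet$ be the \v Cech nerve of $X_0=\B T\times\B A\to B$, and let $H_\bullet$ be the \v Cech nerve of $H_0=E_0^n\times\Ell_0(A)\to H$. Then $X_k=(\Fl^k\sslash T)\times\B A$. We have $|X_\bullet|\simeq B$, since representations of abelian groups split into characters.

A map $\B C\to B$ determines a morphism $\Ell_0(C)\to H$, which sends the representation $\bigoplus\chi_i$ to the divisor $\sum[\chi_i]$. These morphisms are natural in $\B C$. For an open set $W\subset H$, a map $X\to B$ and an invertible sheaf $\cL$ on $B$, we can therefore define
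\[
\Gamma_W(X,\cL)=\lim_{\B C\to X}\Gamma\bigl(\Ell(C)|_W,\cL\bigr).
\]
This is a Zariski sheaf in $W$, and it takes colimits in $X$ to limits. Write $W_k\subset H_k$ for the preimage of $W$.

\subsection{Flag varieties}

\begin{lemma}\label{lem:flags}
If $W$ is affine, the projections $X_k\to X_0$ induce an isomorphism of cosimplicial graded rings
\[
\cO(W_\bullet)\otimes_{\pi_0R}\pi_*R\cong\pi_*\Gamma_W(X_\bullet,\cO).
\]
\end{lemma}
\begin{proof}
By (E1) and (E2), $\Gamma_W(X_k,\cO)$ is the module of sections over $W_0$ of the pullback of $\cE_T(\Fl)^{\otimes k}$.

We first treat $k=1$. The Bruhat decomposition filters $\cE_T(\Fl)$ with quotients $\cL(V_w)$ for $w\in\Sigma_n$. Here $V_w$ has one weight $(\chi_i\chi_j^{-1})^{\pm1}$ for each inversion $\{i,j\}$ of $w$. Over $R_0$ these quotients are even. Hence $\cE_T(\Fl)$ is flat and locally free of rank $n!$, over $R_0$ and so over $R$.

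Restriction to the fixed points gives a map
\[
\rho\colon\pi_0\Gamma_W(X_1,\cO)\longrightarrow\prod_{w\in\Sigma_n}\cO(W_0).
\]
It is triangular for the Bruhat filtration, and its diagonal entries are the Euler classes of the $V_w$. Let $\Delta_{ij}\subset H_0$ be the divisor $x_i=x_j$. Each pair $\{i,j\}$ is an inversion of half of the permutations, so by (E3) the determinant of $\rho$ cuts out the Cartier divisor
\[
\Delta=\frac{n!}{2}\sum_{i<j}\Delta_{ij}.
\]
In particular, $\rho$ is injective.

The two projections give a map $\cO(W_0)\otimes_{\pi_0R}\cO(W_0)\to\pi_0\Gamma_W(X_1,\cO)$. Its composite with $\rho$ is $a\otimes b\mapsto(a\cdot w^*b)_w$, which factors through $\cO(W_1)$. As $\rho$ is injective, we obtain a map
\[
\varphi\colon\cO(W_1)\longrightarrow\pi_0\Gamma_W(X_1,\cO)
\]
of locally free $\cO(W_0)$-modules of rank $n!$.

The scheme $W_1\to W_0$ parametrizes orderings of the divisor $\sum[x_i]$, so it is a tower of divisors of degrees $n,n-1,\dots,1$. Applying the Vandermonde formula at each stage shows that $\det(\rho\varphi)$ also cuts out $\Delta$. (On the affine line, this is the identity $\det(w(x^a))=\pm\prod_{i<j}(x_i-x_j)^{n!/2}$ for the monomials $x^a$ with $a_i\leq n-i$.) Thus $\det\varphi$ is a unit, and $\varphi$ is an isomorphism.

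The case of general $k$ follows by taking tensor powers over $\cO(W_0)$. The isomorphisms respect the cosimplicial structure, because both sides are generated by the images of the projections.
\end{proof}

\subsection{The determinant}
Put $B'=\B S^1\times\B A$, and let $\det\colon B\to B'$ be the determinant. It corresponds to the projective bundle $s\colon H\to\Ell_0(S^1\times A)$.

\begin{lemma}\label{lem:det}
\begin{enumerate}[label=\textup{(\roman*)}]
\item For every invertible sheaf $\mathcal N$ on $B'$, the map $\Gamma(B',\mathcal N)\to\Gamma(B,\det^*\mathcal N)$ is an equivalence.
\item Let $\cL$ be an invertible sheaf on $B$. Suppose that $\cL|_{X_0}$ is flat, and that $\pi_0\cL|_{X_0}$ is numerically trivial on the geometric fibres of $H_0\to\Ell_0(S^1\times A)$. Then $\cL$ is pulled back from $B'$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\cL$ be as in (ii), and let $W$ be affine. The module $\Gamma_W(X_0,\cL)$ is dualizable. So along each projection $X_k\to X_0$ we have
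\[
\Gamma_W(X_k,\cL)\simeq\Gamma_W(X_k,\cO)\otimes_{\Gamma_W(X_0,\cO)}\Gamma_W(X_0,\cL).
\]
By Lemma~\ref{lem:flags}, $\pi_0\Gamma_W(X_\bullet,\cL)$ is a descent datum for the faithfully flat map $W_0\to W$. As $W$ varies, these data define a line bundle $\cL_0$ on $H$. The spectral sequence of the totalization collapses by flat descent, and gives
\[
\pi_*\Gamma_W(B,\cL)\cong\cL_0(W)\otimes_{\pi_0R}\pi_*R.
\]

The map $H_0\to H$ is finite and surjective, so $\cL_0$ has degree zero on the fibres of $s$. Hence $\cL_0=s^*\mathcal N_0$ for a line bundle $\mathcal N_0$. Let $W'\subset\Ell_0(S^1\times A)$ be affine. Using a finite affine cover of $s^{-1}W'$ and the cohomology of projective space, we get
\[
\pi_*\Gamma_{s^{-1}W'}(B,\cL)\cong\mathcal N_0(W')\otimes_{\pi_0R}\pi_*R.
\]
These modules form a flat invertible sheaf $\det_*\cL$ on $B'$. The map $\det^*\det_*\cL\to\cL$ is an equivalence on $X_0$, and hence on $B$. This proves (ii).

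Taking $\cL=\cO$ shows that $\Gamma(W',\cO)\to\Gamma_{s^{-1}W'}(B,\cO)$ is an equivalence for every affine $W'$. Tensoring with the dualizable module $\Gamma(W',\mathcal N)$ and gluing over $W'$ proves (i).
\end{proof}

\begin{proposition}\label{prop:divisors}
\begin{enumerate}[label=\textup{(\roman*)}]
\item $\iHom(\fm^2,\cO)\simeq0$.
\item $\tau_{\geq0}\iHom(\fm^2,U)\simeq0$.
\item The composite $\fm\otimes_{\bku}\fm^2\to\bku\xrightarrow{J}P$ is null.
\end{enumerate}
\end{proposition}
\begin{proof}
The map $\bku(A)\to\tau_{\geq0}(\tau_{\leq2}ku)^{BA}$ is surjective on homotopy groups, so its target is $(\bku/\fm^2)(A)$. Each summand of fixed rank in $\Omega^\infty(\bku/\fm^2)$ is therefore $\B S^1$. Let $\cW$ be the presheaf of $E_\infty$-monoids obtained by adjoining a disjoint unit to the summands of positive rank. The map $\cV\to\cW$ is the determinant in each positive rank, and its group completion is $\bku\to\bku/\fm^2$.

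Apply Lemma~\ref{lem:det}(i) to one factor at a time, writing the other factors as a colimit of representables. It shows that pullback along
\[
\cV^k\times\B A\longrightarrow\cW^k\times\B A
\]
preserves the global sections of every invertible sheaf. So this map induces an equivalence on spaces of maps into $\Omega^\infty\Sigma^j\cO$, for every $j$. It also induces an inclusion of components on spaces of maps into $\Omega^\infty P$.

Regard $E_\infty$-monoids as $\Gamma$-spaces. A space of $E_\infty$-maps out of $\cV$ is then a limit of spaces of maps from the powers $\cV^k$ to powers of the target, and likewise for $\cW$. For the targets $\Omega^\infty\Sigma^j\cO$ this gives (i). For the target $\Omega^\infty P$ it shows that
\begin{equation}\label{eq:components}
\Map\bigl((\bku/\fm^2)\otimes\B A_+,P\bigr)\longrightarrow\Map(\bku\otimes\B A_+,P)
\end{equation}
is an inclusion of components. Its image consists of the maps whose underlying invertible sheaf on $\cV\times\B A$ descends to $\cW\times\B A$. The fibre of \eqref{eq:components} over zero is $\Map(\fm^2\otimes\B A_+,U)$, which proves (ii).

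By (ii), the presheaf of $\bku$-modules $D=\tau_{\geq0}\iHom(\fm^2,P)$ is discrete. The restriction of $J$ to $\fm^2$ is an element $j\in D(e)$. The map in (iii) is adjoint to the $\bku$-linear map $\fm\to D$ given by $a\mapsto a\cdot j$, which is determined by its effect on $\pi_0\fm=I$. The group $I(A)$ is spanned by pullbacks of $L-1\in I(S^1)$. So it suffices to show that $(L-1)\cdot j=0$ in $D(S^1)$.

This element is the restriction to $\fm^2$ of the map $\bku\otimes\B S^1_+\to P$ with underlying sheaf $\cL(V\otimes L)\otimes\cL(V)^{-1}$. On $\B T\times\B S^1$ this sheaf is flat. By (E3), its $\pi_0$ is
\[
\bigotimes_{i=1}^n\cO\bigl([x_i=0]-[x_i+y=0]\bigr)\qquad\text{on }E_0^n\times E_0,
\]
which is algebraically trivial on $E_0^n\times\{y\}$ for every $y$. By Lemma~\ref{lem:det}(ii), the sheaf descends to $\cW\times\B S^1$. Hence the map lies in the image of \eqref{eq:components}, and it vanishes on $\fm^2$.
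\end{proof}

\section{Vanishing on the chromatic strata}\label{sec:gluing}

It remains to compare $\fm\otimes_{\bku}\fm^2$ with $\fm^3$. Put
\[
F=\fib\bigl(\fm\otimes_{\bku}\fm^2\longrightarrow\fm^3\bigr).
\]
By Lemma~\ref{lem:filtration}, $F$ is toral. In this section all presheaves are therefore restricted to $\Tori$. Our goal is to show that $\Map(F,U)$ is contractible.

\subsection{The obstruction presheaf}
All tensor products over $RU$ below are derived.

\begin{lemma}\label{lem:layers}
The presheaf $F$ has a finite filtration with quotients $q^*F_0$, $q^*F_1$ and $q^*F_2$, where
\[
F_0=\fib(I\otimes_{RU}I^2\to I^3),\qquad F_1=\Sigma^2I\otimes_{RU}M,\qquad F_2=\Sigma^4I\otimes_{RU}\ZZ .
\]
Each $F_i$ is a presheaf of connective $H\ZZ$-modules on $\Lat$, and $F_i(e)=0$.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:filtration}(i), multiplication by $\beta$ gives cofibre sequences
\begin{equation}\label{eq:beta}
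\Sigma^2\bku\to\fm\to I,\qquad \Sigma^2\fm^2\to\fm^3\to I^3 .
\end{equation}
Tensor the first with $\fm^2$ and map it to the second. The map on left-hand terms is the identity, so
\[
F\simeq\fib\bigl(I\otimes_{RU}(RU\otimes_{\bku}\fm^2)\to I^3\bigr).
\]
The $RU$-module $RU\otimes_{\bku}\fm^2=\fm^2/\beta$ has homotopy presheaves $I^2$, $I/I^2=M$ and $RU/I=\ZZ$, in degrees $0$, $2$ and $4$. Its Postnikov filtration induces the required filtration of $F$. The quotients come from $\Lat$, because discrete presheaves of rings and modules do. Finally, $I\otimes_{RU}I^2\to I^3$ is surjective on $\pi_0$, and $I(e)=0$.
\end{proof}

In particular $F$ is connective, on $\Tori$ and hence on $\Orb$.

Let $M^\vee$ denote the dual lattice. For a presheaf of spectra $Y$ on $\Lat$, viewed as a functor of $M$, put
\[
Y\langle h\rangle=|Y(B_\bullet\ZZ^h)|,
\]
where $B_\bullet\ZZ^h$ is the bar construction, regarded as a simplicial lattice.

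\begin{lemma}\label{lem:cube}
\begin{enumerate}[label=\textup{(\roman*)}]
\item For every spectrum $Z$, we have $\map\bigl(Y,Z^{(BM^\vee)^h}\bigr)\simeq\map(Y\langle h\rangle,Z)$.
\item We have $I^3\langle1\rangle\simeq I^3\langle2\rangle\simeq0$. Moreover, $I^2\langle1\rangle\simeq0$ and $I\langle1\rangle\simeq M\langle1\rangle\simeq\Sigma H\ZZ$.
\end{enumerate}
\end{lemma}
\begin{proof}
The right adjoint of evaluation at a lattice $N$ sends $Z$ to the functor $M\mapsto Z^{\Hom(M,N)}$. Since $(BM^\vee)^h=|\Hom(M,B_\bullet\ZZ^h)|$, part (i) follows.

For (ii), note that $I\langle h\rangle$ is the reduced chain complex of the torus $B\ZZ^h$. Its homology is $\Lambda^j\ZZ^h$ in degree $j\geq1$. We have $I/I^2=M$ and $I^2/I^3=\Sym^2M$. Also $M\langle h\rangle=\Sigma\ZZ^h$, and $(\Sym^2M)\langle h\rangle=\Sigma^2\Lambda^2\ZZ^h$ by d\'ecalage \cite[I.4.3.2]{Ill}.

The map $I\langle h\rangle\to M\langle h\rangle$ is an isomorphism on $\pi_1$. For $h\leq2$, it follows that $I^2\langle h\rangle=\Sigma^2\Lambda^2\ZZ^h$, and that its homotopy is generated by products of two classes of degree one. The same products generate $\pi_2(\Sym^2M)\langle h\rangle$. Hence $I^2\langle h\rangle\to(\Sym^2M)\langle h\rangle$ is an equivalence, and its fibre $I^3\langle h\rangle$ vanishes.
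\end{proof}

The functor $\mathrm{gl}_1$ preserves limits, with values in connective spectra. So for every connective presheaf $Y$ on $\Lat$, \eqref{eq:q} gives
\begin{equation}\label{eq:units}
\Map(q^*Y,U)\simeq\Map\bigl(Y,\mathrm{gl}_1(q_*\cO)\bigr),\qquad (q_*\cO)(T)=\cO(T)^{hBT}.
\end{equation}
We also note that $\Lat$ has a zero object. Hence a map from $Y$ to a constant presheaf $Z$ on $\Lat$ is the same as a map $Y(e)\to Z$.

\subsection{Height zero}

\begin{proposition}\label{prop:rational}
If $R$ is rational, then $\Map(F,U)$ is contractible.
\end{proposition}
\begin{proof}
We first replace $U$ by $\cO$. Let $\mathfrak n$ be the nilradical of $\pi_0\cO$. By \eqref{eq:coh}, $\pi_0\cO/\mathfrak n$ is a constant presheaf. Let $U'\subset U$ be the union of the components in $1+\mathfrak n$, and let $\cO'\subset\tau_{\geq0}\cO$ be the union of the components in $\mathfrak n$. The quotients $U/U'$ and $(\tau_{\geq0}\cO)/\cO'$ are constant and discrete. Since $F$ is connective and $F(e)=0$, we get
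\[
\Map(F,U)\simeq\Map(F,U'),\qquad \Map(F,\cO)\simeq\Map(F,\cO').
\]
Now $U'$ and $\cO'$ are the points of the formal groups $\widehat{\mathbb G}_m$ and $\widehat{\mathbb G}_a$ over $\QQ$, with values in the rational $E_\infty$-ring $\tau_{\geq0}\cO$. The logarithm therefore gives a natural equivalence $U'\simeq\cO'$. So it suffices to show that $\map(F,\cO)=0$.

By Proposition~\ref{prop:divisors}(i), $\map(-,\cO)$ vanishes on the toral presheaves $\fm^2$ and $\fm\otimes_{\bku}\fm^2$. By \eqref{eq:beta}, it remains to show that $\map(q^*I^3,\cO)=0$.

For a connective presheaf $Y$, the spectrum $\map(Y,Z)$ vanishes as soon as $\map(Y,\pi_nZ)$ vanishes for all $n$. By \eqref{eq:coh}, it is thus enough to consider the targets $q^*(\Lambda^aM\otimes N)$, where $N$ is a rational vector space. By \eqref{eq:q}, the homotopy presheaves of $q_*q^*(\Lambda^aM\otimes N)$ are
\[
H^{3b}(B^2T;\Lambda^aM\otimes N)=\Lambda^aM\otimes\Lambda^bM\otimes N .
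\]
We are reduced to proving that $\map(I^3,\Lambda^aM\otimes\Lambda^bM\otimes N)=0$ on $\Lat$.

This target is a summand of $H^{a+b}((BM^\vee)^2;N)$. Multiplication by $2$ on $M$ is a natural endomorphism of the presheaf $HN^{(BM^\vee)^2}$, and it acts by $2^i$ on $H^i$. Its generalized eigenspaces split the presheaf into its cohomology groups. Hence the spectrum in question is a shift of a retract of
\[
\map\bigl(I^3,HN^{(BM^\vee)^2}\bigr)\simeq\map(I^3\langle2\rangle,HN),
\]
which vanishes by Lemma~\ref{lem:cube}.
\end{proof}

\subsection{Height two}
For the next two propositions we fix a prime $p$.

\begin{proposition}\label{prop:two}
If $R$ is $K(2)$-local, then $\Map(F,U)$ is contractible.
\end{proposition}
\begin{proof}
We claim that the unit $R\to\cO(T)^{hBT}$ is an equivalence for every torus $T$. Given this, $\mathrm{gl}_1(q_*\cO)$ is constant. Since $F_i(e)=0$, the proposition then follows from \eqref{eq:units} and Lemma~\ref{lem:layers}.

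We have $\cO(T\times T')=\cO(T)\otimes_R\cO(T')$, and these modules are perfect. So it suffices to treat $T=S^1$.

Let $C=C_{p^k}\subset S^1$. The orientation identifies $R^{BC}$ with the ring of functions on the $p^k$-torsion of the formal group of $E$ \cite{Lur18}. Over $L_{K(2)}R_0$ the curve has supersingular reduction, so this subgroup is all of $E[p^k]$. Thus the natural maps $\cO(C^n)\to R^{BC^n}$ are equivalences, over $L_{K(2)}R_0$ and hence over $R$.

The bar construction $\B S^1\times(\B C)^\bullet$ for the translation action is sent by $\Ell$ to the \v Cech nerve of the finite flat cover $[p^k]\colon E\to E$. By flat descent,
\[
\cO(S^1)\xrightarrow[\ \simeq\ ]{[p^k]^*}\Tot\cO(S^1\times C^\bullet)\simeq\Tot\cO(S^1)^{(BC)^\bullet}=\cO(S^1)^{hBC}.
\]
Under these equivalences, restriction from $BC_{p^{k+1}}$ to $BC_{p^k}$ corresponds to $[p]^*$.

The fibre of $B^2C_{p^\infty}\to B^2S^1$ is $K(\ZZ[1/p],2)$, which is acyclic mod $p$. As $\cO(S^1)$ is $p$-complete, we obtain
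\[
\cO(S^1)^{hBS^1}\simeq\lim\bigl(\cdots\xrightarrow{[p]^*}\cO(S^1)\xrightarrow{[p]^*}\cO(S^1)\bigr).
\]
The map $[p]^*$ acts by $p$ on $H^1(E_0,\cO)$, and hence on the homotopy groups of the $p$-complete spectrum $\cO(S^1)/R$. Therefore the limit is $R$.
\end{proof}

\subsection{Height one}

\begin{lemma}\label{lem:ordinary}
Let $R$ be an algebra over $R_1=L_{K(1)}(R_0\otimes KU)$. There is an equivalence of presheaves of $E_\infty$-rings on $\Tori$
\[
\cO\simeq q^*\bigl(R^{BM^\vee}\bigr).
\]
\end{lemma}
\begin{proof}
Both sides commute with base change, so we may take $R=R_1$. This ring is even, $\pi_0R$ is $p$-complete and $p$-torsion free, and the formal group of $E_0$ is $\widehat{\mathbb G}_m$. Hence $\mu_{p^k}$ is a subgroup of $E_0$, and the Weil pairing identifies $E_0[p^k]/\mu_{p^k}$ with $\ZZ/p^k$.

Put $E_k=E_0/\mu_{p^k}$. Multiplication by $p$ induces a tower of \'etale isogenies $f\colon E_{k+1}\to E_k$ of degree $p$, in which $E_k\to E_0$ is Galois with group $\ZZ/p^k$. The map $f^*$ on $H^1(\cO)$ is the differential of the dual isogeny $f^\vee$. Since $f^\vee f=[p]$ and $f$ is \'etale, $f^*$ is $p$ times an isomorphism.

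The covers $E_k\otimes M^\vee\to E_0\otimes M^\vee=\Ell_0(T)$ carry actions of $M^\vee$ through $M^\vee/p^k$. The covers and the actions are strictly functorial in $T\in\Lat$. A spectral scheme has the same \'etale site as its underlying scheme. So they lift uniquely to covers of $\Ell(T)$ with $M^\vee$-action, functorially in $\B T\in\Tori$. Let $\cO_k(T)$ be the ring of functions on the $k$th cover, and put
\[
\cO_\infty(T)=\bigl(\colim_k\cO_k(T)\bigr)^\wedge_p .
\]
We have natural maps
\[
R^{BM^\vee}\longrightarrow\cO_\infty(T)^{hM^\vee}\longleftarrow\cO(T),
\]
and we show that both are equivalences.

The homotopy groups of $\cO_k(T)$ are described by \eqref{eq:coh}, with $E_k$ in place of $E_0$. On the quotient indexed by $j$, the transition map is $p^j$ times an isomorphism. Thus $p$ is invertible on $\colim_k\cO_k(T)/R$, and so $R\to\cO_\infty(T)$ is an equivalence. This handles the left-hand map.

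The right-hand map can be checked modulo $p$. There we may omit the completion, since $(-)^{hM^\vee}$ is a finite limit. Let $\mathcal A$ be the colimit of the pushforwards to $\Ell_0(T)$ of the sheaves $\cO/p$ on the covers. It suffices to show that $H^*(M^\vee;\mathcal A)$ is $\cO/p$, concentrated in degree zero. After faithfully flat base change to the limit of the covers, $\mathcal A$ becomes $\cO/p\otimes\colim_k\Map(M^\vee/p^k,\mathbb F_p)$. By Shapiro's lemma,
\[
\colim_kH^*\bigl(M^\vee;\Map(M^\vee/p^k,\mathbb F_p)\bigr)=\colim_kH^*(p^kM^\vee;\mathbb F_p)=\mathbb F_p,
\]
as required.
\end{proof}

\begin{proposition}\label{prop:one}
If $R$ is $K(1)$-local, then $\Map(F,U)$ is contractible.
\end{proposition}
\begin{proof}
The ring $R$ is the totalization of $L_{K(1)}(R\otimes KU^{\otimes(\bullet+1)})$. Since $\cO(T)$ is obtained by tensoring $R$ with a perfect $R_0$-module, it commutes with limits in $R$, and so does $\Map(F,U)$. We may therefore assume that $R$ is a $K(1)$-local $R_1$-algebra.

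The space $K(\ZZ^r,3)$ has the $K(1)$-homology of a point \cite{RW}, so $R^{K(\ZZ^r,3)}\simeq R$. We use this twice. First, together with Lemma~\ref{lem:ordinary} and \eqref{eq:q}, it gives $q_*\cO\simeq R^{BM^\vee}$. By \eqref{eq:units} and Lemma~\ref{lem:cube}(i),
\[
\Map(q^*F_i,U)\simeq\Map(F_i\langle1\rangle,\mathrm{gl}_1R).
\]
Second, it shows that the space of pointed maps $K(\ZZ,3)^r\to GL_1R$ is contractible for all $r$. Hence the space $\Map(\Sigma^3H\ZZ,\mathrm{gl}_1R)$ of $E_\infty$-maps is contractible. Taking colimits, the same holds with $\Sigma^3H\ZZ$ replaced by any $H\ZZ$-module whose homotopy lies in degrees at least $3$.

The functor $(-)\langle1\rangle$ commutes with fibres and with derived tensor products. By Lemma~\ref{lem:cube}(ii), $F_0\langle1\rangle=0$, the homotopy of $F_1\langle1\rangle$ lies in degrees at least $4$, and that of $F_2\langle1\rangle$ lies in degrees at least $5$. Now apply Lemma~\ref{lem:layers}.
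\end{proof}

\subsection{Gluing the strata}

\begin{proposition}\label{prop:glue}
For every $R_0$-algebra $R$, the space $\Map(F,U)$ is contractible.
\end{proposition}
\begin{proof}
As noted above, $\Map(F,U)$ commutes with limits in $R$. The localization of $R$ at each prime is $E(2)$-local, because $R$ is an $R_0$-module. So there are pullback decompositions
\[
R\simeq\Bigl(\prod_pR^\wedge_p\Bigr)\times_{(\prod_pR^\wedge_p)_\QQ}R_\QQ,\qquad
R^\wedge_p\simeq L_{K(1)}R\times_{L_{K(1)}L_{K(2)}R}L_{K(2)}R .
\]
Thus $R$ is an iterated limit of $R_0$-algebras that are rational, $K(1)$-local or $K(2)$-local. Propositions~\ref{prop:rational}, \ref{prop:two} and \ref{prop:one} apply to these, and a limit of contractible spaces is contractible.
\end{proof}

\section{The equivariant $\sigma$-orientation}\label{sec:orientation}

We now return to presheaves on $\Orb$, and we allow any oriented elliptic curve $E$ over an $E_\infty$-ring or a non-connective spectral Deligne--Mumford stack. The presheaf $P$ and the map $J$ are defined by \'etale descent.

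\subsection{Existence and uniqueness}

\begin{theorem}\label{thm:main}
The space of null-homotopies of $J\colon\mathbf{bu}\langle6\rangle\to P$ is contractible.
\end{theorem}
\begin{proof}
The presheaf $P$ satisfies \'etale descent on the base. So the space in question is the limit of the corresponding spaces over those affine \'etale opens of the base which map to an affine chart of the moduli stack. We may therefore assume that the base is an $R_0$-algebra $R$.

Consider the cofibre sequence of connective presheaves
\[
\fm\otimes_{\bku}\fm^2\longrightarrow\fm^3\longrightarrow\Sigma F .
\]
By Proposition~\ref{prop:divisors}(iii), $J|_{\fm^3}$ factors through $\Sigma F$. The space $\Map(\Sigma F,P)\simeq\Map(F,U)$ is contractible by Proposition~\ref{prop:glue}. Hence $J|_{\fm^3}$ is null.

The null-homotopies then form a torsor under $\Map(\fm^3,U)$. The space $\Map(\Sigma F,U)$ is contractible by Proposition~\ref{prop:glue}. The space
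\[
\Map(\fm\otimes_{\bku}\fm^2,U)\simeq\Map_{\bku}\bigl(\fm,\tau_{\geq0}\iHom(\fm^2,U)\bigr)
\]
is contractible by Proposition~\ref{prop:divisors}(ii). Therefore $\Map(\fm^3,U)$ is contractible.
\end{proof}

We denote this null-homotopy by $\sigma$. By uniqueness, it is compatible with base change.

At the trivial group, $J$ is the negative of the usual $J$-homomorphism $ku\to\mathrm{pic}(R)$. So $\sigma$ gives an $E_\infty$-map $MU\langle6\rangle\to R$ by \cite{ABGHR}.

\begin{proposition}\label{prop:AHS}
If $R$ is an even periodic ring, this map is the $\sigma$-orientation of Ando, Hopkins and Strickland.
\end{proposition}
\begin{proof}
By \cite{AHS}, a homotopy ring map $MU\langle6\rangle\to R$ is determined by the Thom class it assigns to $\xi=\prod_{i=1}^3(1-L_i)$ over $(\mathbb{CP}^\infty)^3$. This class is a trivialization of the line bundle $\Theta^3(\cO(-[0]))$ on the formal completion of $E_0^3$. Their $\sigma$-orientation corresponds to the restriction of the unique trivialization on $E_0^3$ that is canonical at the origin.

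The class $\xi$ lies in $I^3(T)=\pi_0\fm^3(T)$ for $T=(S^1)^3$. Hence $\sigma$ trivializes $J(\xi)$ on all of $\Ell(T)$, and $\pi_0J(\xi)=\Theta^3(\cO(-[0]))$ by (E3). This trivialization is canonical at the origin, because $\xi$ restricts to zero on the trivial group. By naturality along $BT\to\B T$, its formal completion is the Thom class of $\xi$ defined by our map.
\end{proof}

\subsection{Thom classes and genera}
Let $G$ be any compact Lie group. A complex $G$-vector bundle $V$ over $X$ is classified by a map $X\sslash G\to\cV$, and so it defines an invertible sheaf $\cL(V)$ on $X\sslash G$. The pullback of the sphere bundle $S(V)\sslash G$ along a map $x\colon\B A\to X\sslash G$ is $S(V_x)\sslash A$. Taking the limit over $x$ gives
\begin{equation}\label{eq:Thom}
\Gamma(X\sslash G,\cL(V))\simeq\fib\bigl(\Gamma(X\sslash G,\cO)\to\Gamma(S(V)\sslash G,\cO)\bigr).
\end{equation}
The right-hand side computes the reduced cohomology of the Thom space $X^V$. The same formula holds after twisting by any invertible sheaf on $X\sslash G$.

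\begin{corollary}\label{cor:Thom}
Let $V$ and $V'$ be complex $G$-vector bundles over $X$, of ranks $n$ and $n'$. A $U\langle6\rangle$-structure on $V-V'$ determines an equivalence $\Sigma^{2n}\cL(V)\simeq\Sigma^{2n'}\cL(V')$, and hence an $R_G^*(X)$-linear isomorphism
\[
\widetilde R_G^{\,*+2n}(X^V)\cong\widetilde R_G^{\,*+2n'}(X^{V'}).
\]
These are natural in $X$, $G$ and $R$, and compatible with direct sums.
\end{corollary}
\begin{proof}
The virtual bundle $V-V'-(n-n')$ defines a map $X\sslash G\to\Omega^\infty\bku$. By the definition of $\fm^3$, and the adjunction between evaluation at $e$ and $Z\mapsto Z^{B(-)}$, a lift of this map to $\Omega^\infty\fm^3$ is precisely a $U\langle6\rangle$-structure.

The Thom sheaf of the trivial line is $\Sigma^{-2}\cO$. So $\sigma$ trivializes $\Sigma^{2n}\cL(V)\otimes(\Sigma^{2n'}\cL(V'))^{-1}$, and we apply \eqref{eq:Thom}. The construction is natural because $\sigma$ is a homotopy of maps of presheaves. It is compatible with direct sums because these are maps of spectra.
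\end{proof}

A \emph{normal $U\langle6\rangle$-structure} on a closed $G$-manifold $N$ consists of the following data: an embedding of $N$ in $V\oplus\mathbb R^k$, with $V$ a complex representation; a complex structure on the normal $G$-bundle $\nu$; and a $U\langle6\rangle$-structure on $\nu-V$.

\begin{corollary}\label{cor:genus}
\begin{enumerate}[label=\textup{(\roman*)}]
\item A closed $G$-manifold $N$ of dimension $d$ with a normal $U\langle6\rangle$-structure has a genus $\sigma_G(N)\in\TMF_G^{-d}(\mathrm{pt})$. It is compatible with restriction along group homomorphisms.
\item Let $G$ be finite, let $V$ be a complex representation of dimension $n$, and put $m=2|G|$. For every based $G$-CW complex $Y$ there is a natural isomorphism
\[
\widetilde{\TMF}_G^{\,*+2mn}(S^{mV}\wedge Y)\cong\widetilde{\TMF}_G^{\,*}(Y).
\]
\end{enumerate}
\end{corollary}
\begin{proof}
(i) Corollary~\ref{cor:Thom} gives an equivalence $\cL(\nu)\otimes\cL(V)^{-1}\simeq\Sigma^{d-k}\cO$ on $N\sslash G$. By \eqref{eq:Thom}, the unit section defines a class of homotopy degree $d-k$ in the reduced cohomology of $N^\nu$, twisted by $\cL(V)^{-1}$. Pull this class back along the collapse map $S^{V\oplus\mathbb R^k}\to N^\nu$. The result lies in
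\[
\pi_{d-k}\Sigma^{-k}\Gamma\bigl(\B G,\cL(V)\otimes\cL(V)^{-1}\bigr)=\pi_d\Gamma(\B G,\cO).
\]
Every step is natural in $G$.

(ii) We have $c_1(mV)=mc_1(V)$ and $c_2(mV)=mc_2(V)+\binom m2c_1(V)^2$. Both vanish, since $|G|$ annihilates $H^i(BG;\ZZ)$ for $i>0$. So $mV$ has a $U\langle6\rangle$-structure, and Corollary~\ref{cor:Thom} trivializes $\Sigma^{2mn}\cL(mV)$ on $\B G$. Pull this trivialization back to $Y\sslash G$ and take reduced sections.
\end{proof}

\subsection{Twists by classes of degree four}
Call a map $\kappa\colon X_{hG}\to K(\ZZ,4)$ \emph{decomposable} if, for every $\B A\to X\sslash G$, the induced class in $H^4(BA;\ZZ)$ is a sum of products of classes of degree two. For example, every class is decomposable when $X$ is a point and $G$ is a product of tori and groups $U(n)$, $SU(n)$ and $Sp(n)$. Indeed, every abelian subgroup of such a group lies in a torus.

\begin{corollary}\label{cor:levels}
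Every decomposable $\kappa$ determines an invertible sheaf $\cL_\kappa$ on $X\sslash G$, naturally and additively in $\kappa$. If $V$ is an $SU(n)$-bundle, then $\cL_{c_2(V)}\simeq\Sigma^{2n}\cL(V)$. For all $G$ and $X$, there is a natural homomorphism
\[
H^3(X_{hG};\ZZ)\longrightarrow R_G^0(X)^\times .
\]
\end{corollary}
\begin{proof}
By Theorem~\ref{thm:main}, $J|_{\fm^2}$ factors uniquely through $\fm^2/\fm^3$. By definition, $\fm^3(A)$ is the connective cover of the fibre of the second Chern class $\fm^2(A)\to(\Sigma^4H\ZZ)^{BA}$. Therefore
\[
\Omega^\infty(\fm^2/\fm^3)(A)\longrightarrow\Map(BA,K(\ZZ,4))
\]
is an inclusion of components. Its image consists of the second Chern classes of the elements of $\pi_0\fm^2(A)$. This group is generated by the products $(\chi-1)(\chi'-1)$, because $\fm^2$ is toral. So the image consists exactly of the sums of products of classes of degree two.

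Thus a decomposable $\kappa$ is the same as a map $X\sslash G\to\Omega^\infty(\fm^2/\fm^3)$. We define $\cL_\kappa$ by composing this map with $J$. The formula for $\cL_{c_2(V)}$ holds by construction. Taking fundamental groups at $\kappa=0$ gives the last assertion.
\end{proof}

\end{document}
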